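\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[equation]{Definition}

\newcommand{\A}{\mathbb{A}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\m}{\mathfrak{m}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\divi}{div}

\begin{document}
\title[Shokurov's conjecture for complete intersections]{Shokurov's rational connectedness conjecture for complete intersections in positive and mixed characteristic}
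\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the fibers of any resolution of a canonical local complete intersection singularity are rationally chain connected, in positive and in mixed characteristic. There is no restriction on the dimension or on the prime. For $F$-rational and BCM-regular complete intersections we prove the same for every proper birational morphism, without assuming that a resolution exists. The rational curves are obtained from Newton polygons of families of jets, and the argument uses neither vanishing theorems nor the minimal model program.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Abhyankar showed that exceptional divisors over a regular scheme are ruled \cite{Abh56}. Shokurov conjectured that a form of this survives over mild singularities: if $X$ is log terminal, every fiber of a proper birational morphism $Y \to X$ should be rationally chain connected \cite{Sho00}. In characteristic zero this is a theorem of Hacon and McKernan \cite{HM07}. Their proof rests on the extension of pluricanonical forms, hence on vanishing theorems which fail when the residue characteristic is $p>0$. In that setting the conjecture has been approached through the minimal model program, which confines it to low dimensions. To our knowledge it has remained open in arbitrary dimension even for isolated hypersurface singularities.

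We prove the conjecture for resolutions of local complete intersections, for which log terminal and canonical mean the same thing. Let $X$ be a normal local complete intersection of finite type over a perfect field of characteristic $p$, over $\Z$, or over the ring of integers of a number field or $p$-adic field. \emph{If $X$ has canonical singularities and admits a resolution, then every geometric fiber of every proper birational morphism $Y \to X$ is rationally chain connected} (Theorem~\ref{thm:global}). The resolution need not have normal crossings, and its only role is to show that log canonical thresholds on $X$ are positive. It can therefore be dispensed with for $F$-rational singularities and for their mixed characteristic analogues, the BCM-regular singularities (Theorem~\ref{thm:local} and Proposition~\ref{prop:examples}). The cone over a smooth plane cubic shows that canonical cannot be weakened to log canonical.

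It follows that exceptional divisors over such an $X$ are uniruled, and that rational maps from $X$ to proper schemes without rational curves are defined everywhere. The theorem also passes to quotients of $X$ by finite groups, including wild ones. We do not prove the conjecture for general log terminal singularities: the complete intersection hypothesis is essential to our method.

\subsection{Technical overview}
Fix an $n$-dimensional complete intersection singularity and a blowup of it with closed fiber $F$. A sufficiently long jet of a general arc through the singular point has a well-defined center in $F$. We will join two points of $F$ by degenerating jets centered at one into jets centered at the other.

Section~\ref{sec:jets} sets up the spaces $J_m$ of $m$-jets. In mixed characteristic we treat $p$ as one more coordinate, so that the valuation ring in which an arc takes values varies with the arc. This preserves two features of equal characteristic. First, rescaling the parameter contracts $J_m$ to the zero jet. Second, raising $m$ by one raises the dimension of each component of a preimage by at least $n$. We also attach a codimension to an arc and study its behavior under blowups (Lemma~\ref{lem:blowup}).

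Section~\ref{sec:estimate} contains the only use of the hypothesis on discrepancies. We show that the jets along which a given function vanishes to order $e$ fall short of the expected dimension of $J_m$ by an amount linear in $e$ (Proposition~\ref{prop:estimate}).

In Section~\ref{sec:newton} we consider a one-parameter family of jets. The center of the special jet may differ from the limit of the nearby centers. We show that the edges of a Newton polygon join these two points by a chain of rational curves in $F$ (Proposition~\ref{prop:newton}). The jets are not required to extend to arcs.

These results are combined in Section~\ref{sec:rcc}. Given $\zeta,\zeta' \in F$, the jets centered at $\zeta$ contain a family of bounded expected codimension whose closure $Z$ contains the zero jet. A highly ramified arc centered at $\zeta'$ has zero $m$-jet, so its longer jets lie over $Z$. By a dimension count they deform, while staying over $Z$, to jets of moderate order. Two Newton polygons then lead from $\zeta'$ to $\zeta$.

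\subsection{Relations to existing literature}
For threefolds in characteristic $p>5$, rational chain connectedness of the fibers of Fano type morphisms was proved by Gongyo, Nakamura, and Tanaka \cite[Sec.~4]{GNT19}. On the global side, Jovinelly, Lehmann, and Riedl have recently shown that globally $F$-regular varieties are rationally chain connected \cite{JLR26}. The corresponding question for globally $+$-regular varieties is studied in \cite{OPTWX26}. The fibers considered here are in general reducible and non-normal, and need not be of Fano type.

The relation between jets of complete intersections and discrepancies is due to Musta\c{t}\u{a} \cite{Mus01} and to Ein, Musta\c{t}\u{a}, and Yasuda \cite{EMY03,EM04}. It was extended to positive characteristic by Zhu \cite{Zhu17} and by Ishii and Reguera \cite{IR17}. Over a field, Proposition~\ref{prop:estimate} is a form of their inversion of adjunction, and we take from them the use of rescaling and of counting equations. We give a proof which also works in mixed characteristic, by a variant of N\'eron's smoothening process \cite[Ch.~3]{BLR90}.

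Our mixed characteristic jets are perfect Greenberg transforms \cite{Gre61} over a varying base ring. The idea that a family of arcs produces rational curves on a birational model is familiar from the Nash problem, in particular from the work of Lejeune-Jalabert and Reguera \cite{LR12}. The filtrations of Section~\ref{sec:newton} are modeled on the Gauss valuations of Witt vectors \cite[Ch.~1]{FF18}.

\section{Conventions}\label{sec:conv}

The following notation is in force throughout.

\begin{itemize}
\item The field $k$ is algebraically closed of characteristic $p>0$. For a perfect ring $A$ we write $W(A)$ for its Witt vectors and $[a]$ for the Teichm\"uller lift of $a \in A$. We set $W=W(k)$.

\item The source and target of a birational morphism are integral. A resolution is a proper birational morphism with regular source.

\item A \emph{germ} is the local ring $R$ of an integral finite type $W$-scheme at a closed point of its special fiber, with $n=\dim R\geq 1$. We allow $p=0$ in $R$. From now on $R$ is a normal germ which is a complete intersection.

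\item We write $R=S/(f_1,\dots,f_r)$, where $S$ is regular of dimension $N=n+r$ with regular parameters $x_1,\dots,x_N$. If $p=0$ in $R$, we take $S$ to be the localization of $k[x_1,\dots,x_N]$ at the origin. Otherwise we take the localization of $W[x_2,\dots,x_N]$ at $(p,x_2,\dots,x_N)$ and set $x_1=p$.

\item The ring $R$ is generically smooth over $k$, respectively $W$. We may therefore fix partial derivatives $\partial_1,\dots,\partial_r$ of $S$ such that $\Theta_0=\det(\partial_a f_i)$ is nonzero in $R$.

\item A \emph{divisor $E$ over $R$} is a discrete valuation ring $\cO_E$ of $\Frac R$ which dominates $R$ and is essentially of finite type over it. Thus all divisors are centered at the closed point. The log discrepancy of $E$ is $a(E)=1+\ord_E(h)$, where the relative dualizing module $\omega_{\cO_E/R}\subset \Frac R$ equals $h^{-1}\cO_E$.

\item A proper $k$-scheme $F$ is \emph{rationally chain connected} if any two distinct $k$-points lie on a connected finite union of rational curves in $F$.

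\item If $F\subset \bP^l_k$ is closed, two $k$-points are \emph{joined in degree $\leq e$} if they are equal or lie on such a union of degree at most $e$. The points joined in degree $\leq e$ to a fixed point form a closed subset of $F$. This is because connected $1$-cycles of bounded degree with rational components form a closed subset of the Chow variety \cite[Sec.~II.2]{Kol96}.
\end{itemize}

\section{Arcs and jets}\label{sec:jets}

Here we define arcs and jets in a way that treats both characteristics at once. The two facts needed later are a lower bound on dimensions of preimages (Lemma~\ref{lem:krull}) and a lower bound on the codimension of an arc (Lemmas~\ref{lem:coords} and \ref{lem:blowup}).

\subsection{Definitions}
Given a perfect $k$-algebra $A$ and a sequence $c=(c_1,c_2,\dots)$ in $A$, set
$$\cO_c(A)=W(A)[[t]]/(\xi), \qquad \xi=p-\sum_{i\geq 1}[c_i]t^i.$$
Thus $\cO_0(A)=A[[t]]$, and $\cO_c(A)/t^m$ depends only on the $c_i$ with $i<m$.

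\begin{Lemma}\label{lem:expansion}
The element $t$ is a nonzerodivisor in $\cO_c(A)$, and each $h \in\cO_c(A)$ has a unique expansion $h=\sum_{i\geq 0}[h^{(i)}]t^i$ with $h^{(i)}\in A$.
\end{Lemma}
\begin{proof}
Since $W(A)$ has no $p$-torsion, $\xi$ is a nonzerodivisor modulo every $t^m$. If $t\alpha=\xi\beta$ it follows that $t$ divides $\beta$, hence that $\alpha\in(\xi)$. If $\alpha\equiv\xi\beta_m \bmod t^m$ for all $m$, it follows that the $\beta_m$ converge, hence again that $\alpha\in(\xi)$. So $\cO_c(A)$ is $t$-torsion free, $t$-adically separated, and complete, and its quotient by $t$ is $A$.
\end{proof}

We call the $h^{(i)}$ the \emph{coefficients} of $h$. If $K$ is a perfect field, $\cO_c(K)$ is a complete discrete valuation ring with uniformizer $t$. Conversely, a complete discrete valuation ring with residue field $K$ and a chosen uniformizer is of this form, with $c$ given by the expansion of $p$.

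\begin{Definition}
An \emph{arc} over $A$ is a collection of elements $x_a^{(i)}\in A$ for $1\leq a\leq N$ and $i\geq 1$. Set $c_i=0$ in equal characteristic and $c_i=x_1^{(i)}$ in mixed characteristic. We identify the arc with the $W$-algebra homomorphism
$$\gamma: S\to \cO_c(A), \qquad x_a\mapsto \sum_{i\geq 1}[x_a^{(i)}]t^i.$$
Its \emph{$m$-jet} is the point $(x_a^{(i)})_{i\leq m}$ of $\A^{Nm}(A)$. When $A$ is a field we write $v(h)$ for the $t$-adic order of $\gamma(h)$, which may be infinite.
\end{Definition}

Expansions are functorial in $A$. Hence for $h\in S$ the $i$th coefficient of $\gamma(h)$ is the value of a universal element $h^{(i)}$ of the perfection of $k[x_a^{(j)}: j\leq i]$. Some $p$-power of $h^{(i)}$ is a polynomial, so its zero set is cut out by one equation. We define the closed subset
$$J_m=\{f_b^{(i)}=0 \text{ for } 1\leq b\leq r,\ 1\leq i\leq m\}\subset \A^{Nm}_k.$$
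Let $\lambda\in k^\times$ act by $x_a^{(i)}\mapsto\lambda^i x_a^{(i)}$. The substitution $t\mapsto[\lambda]t$ shows that $h^{(i)}$ is then multiplied by $\lambda^i$ for every $h$. In particular $J_m$ is invariant, and every nonempty closed invariant subset contains the zero jet.

\begin{Lemma}\label{lem:krull}
Let $m\leq M$ and let $Z\subset J_m$ be closed and irreducible. Every irreducible component of the preimage of $Z$ in $J_M$ has dimension at least $\dim Z+n(M-m)$.
\end{Lemma}
\begin{proof}
The preimage is cut out of $Z\times\A^{N(M-m)}$ by $r(M-m)$ equations.
\end{proof}

\begin{Lemma}\label{lem:arcs}
Let $Y\to\Spec R$ be proper and birational, let $\zeta$ be a closed point of its closed fiber, and let $h\in S$ be nonzero in $R$. For every $m$ there is an arc over $k$ which factors through a local homomorphism out of $\cO_{Y,\zeta}$, satisfies $v(h)<\infty$, and has zero $m$-jet.
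\end{Lemma}
\begin{proof}
We may assume $h\in\m_S$. It is a nonzerodivisor in the completion $B$ of $\cO_{Y,\zeta}$, so it extends to a system of parameters $h,h_2,\dots,h_d$. Choose a prime $\mathfrak p\supset(h_2,\dots,h_d)$ with $\dim B/\mathfrak p=1$. Then $h\notin\mathfrak p$, and the normalization of $B/\mathfrak p$ is a complete discrete valuation ring with residue field $k$. Adjoin an $(m+1)$st root $t$ of a uniformizer.
\end{proof}

\subsection{Codimension}
Fix an arc $\gamma:S\to V=\cO_c(K)$ over a perfect field $K$. A \emph{chart} is a regular local ring $S\subset T\subset\Frac S$, essentially of finite type over $S$, together with an extension of $\gamma$ to a local homomorphism $T\to V$. We require that $d+\trdeg_k\kappa=N$, where $d$ is the dimension of $T$ and $\kappa$ its residue field. \emph{Coordinates} on $T$ consist of regular parameters $y_1,\dots,y_d$ and lifts $z_1,\dots,z_{N-d}$ of a separating transcendence basis of $\kappa/k$.

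For $m\geq 1$, let $K_m(T)\subset K$ be the perfect field generated over $k$ by the coefficients $h^{(i)}$ of $\gamma(h)$ with $h\in T$ and $i<m$. Set
$$\delta_m(T)=Nm-\trdeg_k K_m(T).$$
We will repeatedly use the following observation. If a perfect subfield $L\supset k$ of $K$ contains $c_i$ for all $i<m$, then the elements of $V/t^m$ with coefficients in $L$ form a $W$-subalgebra $V_{L,m}$. This applies whenever $L\supset K_m(T)$, because $p\in T$.

\begin{Lemma}\label{lem:coords}
The perfect field $K_{m+1}(T)$ is generated over $K_m(T)$ by the $m$th coefficients of any coordinates. Consequently $\delta_m(T)$ is nondecreasing in $m$, and its limit $\delta(T)$ satisfies
$$\delta(T)\geq v(y_1)+\dots+v(y_d).$$
\end{Lemma}
\begin{proof}
Let $L$ be the perfect field so generated. Modulo $t^{m+1}$ each $\gamma(y_a)$ lies in $tV_{L,m}$, and modulo $t^m$ all of $\gamma(T)$ lies in $V_{L,m}$. Hence $\gamma(\m_T)\subset tV_{L,m}$ modulo $t^{m+1}$. Since $p\in\m_T$ we get $c_m\in L$, so $V_{L,m+1}$ is a subring of $V/t^{m+1}$.

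For $h\in T$, the class of $\gamma(h)$ in $V/t^{m+1}$ is the sum of $[h^{(m)}]t^m$ and an element of this subring. The ideal $t^mV/t^{m+1}\cong K$ has square zero. It follows that $h\mapsto h^{(m)} \bmod L$ is a $W$-linear derivation $T\to K/L$, where $T$ acts through $\kappa\subset L$. It kills $\m_T$ and the $z_a$. Since $\kappa$ is separable algebraic over the field generated by $k$ and the $z_a$, the derivation is zero. This proves the first claim.

The field $K_1(T)$ is the perfect closure of $\kappa$, so $\delta_1(T)=d$. By the first claim, $\delta_{m+1}(T)-\delta_m(T)$ is at least the number of $a$ with $v(y_a)>m$. Summing over $m$ gives the rest.
\end{proof}

Suppose $j=\min_{h\in\m_T}v(h)$ is finite, and choose $y\in\m_T$ with $v(y)=j$. Then $\gamma$ extends to $T[\m_T/y]$, and we let $T'$ be the localization of this ring at the preimage of $tV$. The quotient $T[\m_T/y]/(y)$ is a polynomial ring over $\kappa$ in $d-1$ variables, so $T'$ is again a chart. We call it the \emph{blowup} of $T$ along $\gamma$. Recall that $\omega_{T'/T}=y^{-(d-1)}T'$.

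\begin{Lemma}\label{lem:blowup}
We have $\delta(T)\geq\delta(T')+(d-1)j$.
\end{Lemma}
\begin{proof}
Since $y\notin\m_T^2$, we can choose coordinates on $T$ with $y_1=y$. Let $L$ be the perfect field generated over $K_m(T')$ by the coefficients of $y,z_1,\dots,z_{N-d}$ with index in $[m,m+j)$. Then $L$ contains all coefficients of these elements with index less than $m+j$. It also contains those of each $y_a$, because
$$t^{-j}\gamma(y_a)=t^{-j}\gamma(y)\cdot\gamma(y_a/y)$$
and both factors lie in $V_{L,m}$ modulo $t^m$. By Lemma~\ref{lem:coords} we get $K_{m+j}(T)\subset L$, hence
$$\trdeg_k K_{m+j}(T)\leq\trdeg_k K_m(T')+(N-d+1)j.$$
This says that $\delta_{m+j}(T)\geq\delta_m(T')+(d-1)j$, and we let $m$ grow.
\end{proof}

\section{Jets of high order}\label{sec:estimate}

We next isolate the condition on discrepancies that our argument needs, and verify it in the cases of interest (Proposition~\ref{prop:examples}). We then convert it into a bound on dimensions of sets of jets (Proposition~\ref{prop:estimate}).

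\subsection{Stably klt germs}

\begin{Definition}
The germ $R$ is \emph{stably klt} if for every nonzero $g\in R$ there is an $\epsilon>0$ such that $a(E)\geq\epsilon\ord_E(g)$ for all divisors $E$ over $R$.
\end{Definition}

\begin{Proposition}\label{prop:examples}
The germ $R$ is stably klt in each of the following cases.
\begin{enumerate}
\item There is a resolution $Y_0\to\Spec R$ whose relative canonical divisor is effective.
\item $R$ has characteristic $p$ and is $F$-rational.
\item $R$ has mixed characteristic and its completion is BCM-regular in the sense of \cite{MS21}.
\end{enumerate}
\end{Proposition}
\begin{proof}
For (1), note that $Y_0$ is excellent and regular, so the order of $g$ at its points is upper semicontinuous and is bounded by some $\nu\geq 1$. Let $T_0$ be the local ring of $Y_0$ at the center of $E$. Repeatedly blowing up the center gives a finite sequence of regular local rings $T_0\subset\dots\subset T_s=\cO_E$, with $d_i=\dim T_i\geq 2$ for $i<s$ \cite{Abh56}. Put $j_i=\ord_E(\m_{T_i})$, so that $j_s=1$. Then
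$$a(E)\geq 1+\sum_{i<s}(d_i-1)j_i\geq\sum_{i\leq s}j_i.$$
Let $\nu_i$ be the order of the strict transform of $g$ in $T_i$. On the next exceptional divisor the strict transform restricts to a nonzero polynomial of degree at most $\nu_i$, so $\nu_{i+1}\leq\nu_i$. Hence $\ord_E(g)=\sum_{i\leq s}\nu_ij_i\leq\nu\, a(E)$.

For (2), a Gorenstein $F$-rational ring which is $F$-finite is strongly $F$-regular. The pair $(R,\epsilon\divi g)$ is then strongly $F$-regular for small rational $\epsilon>0$, and such pairs are klt \cite[Thm.~3.3]{HW02}.

For (3), the pair $(\widehat R,\epsilon\divi g)$ has trivial BCM test ideal for small rational $\epsilon>0$ by \cite[Thm.~C]{MS21}. It is therefore klt by \cite[Thm.~B]{MS21}. A divisor over $R$ lies in the closed fiber of a normal projective birational model. Base change along the regular morphism $R\to\widehat R$ preserves this fiber, the normality of the model, the discrepancy, and the order of $g$.
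\end{proof}

By \cite[Thm.~F]{MS21}, case (3) includes every mixed characteristic $R$ for which some quotient $R/h$ is $F$-rational of characteristic $p$.

\subsection{The dimension estimate}
For the rest of this section we fix $g\in\m_S$ with nonzero image in $R$.

\begin{Proposition}\label{prop:estimate}
Suppose $\epsilon>0$ satisfies $a(E)\geq\epsilon\ord_E(g)$ for all divisors $E$ over $R$. Then for $1\leq e\leq m$, the subset of $J_m$ on which $g^{(i)}=0$ for all $i<e$ has dimension at most $n(m+1)-\epsilon e$.
\end{Proposition}

The main step is to extract a divisor over $R$ from an arc which only approximately satisfies the equations of $R$.

\begin{Lemma}\label{lem:neron}
Given integers $b\geq 1$ and $C$, there is a $\mu_0$ with the following property. Let $\mu\geq\mu_0$, and let $\gamma$ be an arc over a perfect field such that
$$v(g\Theta_0)\leq b,\qquad v(f_i)\geq\mu \text{ for all } i,\qquad \delta(S)\leq r\mu+C.$$
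Then there are a divisor $E$ over $R$ and an integer $q\geq 1$ with $q\,a(E)\leq C$ and $q\ord_E(g)=v(g)$.
\end{Lemma}
\begin{proof}
Set $B=|C|+(r+3)b$ and $\mu_0=2B+3b+1$. We construct a sequence of charts $T$. Each is equipped with elements $\phi_1,\dots,\phi_r\in\m_T$, integers $\mu_i\leq v(\phi_i)$, derivations $D_1,\dots,D_r$ of $T$, and elements $u,\eta\in T$. We start with
$$T=S,\qquad \phi_i=f_i,\qquad \mu_i=\mu,\qquad D_a=\partial_a,\qquad u=\eta=1.$$
At each stage let $d=\dim T$, and let $y\in\m_T$ have minimal value $j$. We always have $j\leq b$, since this holds for $S$ and since $y$ lies in the maximal ideal of the blowup. There are three cases.

\begin{enumerate}
\item[(i)] The $\phi_i$ are linearly dependent in $\m_T/\m_T^2$. Choose a relation $\sum\lambda_i\phi_i\in\m_T^2$ in which each $\lambda_i$ is zero or a unit, and not all are zero. Among the $i$ with $\lambda_i\neq 0$ choose $i_0$ with $\mu_{i_0}$ least, and replace $\phi_{i_0}$ by $\sum\lambda_i\phi_i$. This preserves the inequality $\mu_{i_0}\leq v(\phi_{i_0})$. Set $s_{i_0}=2$, and $s_i=1$ for $i\neq i_0$.
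\item[(ii)] The $\phi_i$ are linearly independent in $\m_T/\m_T^2$ and $d\geq r+2$. Set $s_i=1$ for all $i$.
\item[(iii)] The $\phi_i$ are linearly independent in $\m_T/\m_T^2$ and $d\leq r+1$. In this case we stop.
\end{enumerate}
In cases (i) and (ii) we pass to the blowup $T'$ along $\gamma$, with
$$\phi_i'=\phi_i/y^{s_i},\quad \mu_i'=\mu_i-s_ij,\quad D_a'=yD_a,\quad u'=uy^{s_1+\dots+s_r},\quad \eta'=\eta y^{d-1}.$$
The $D'_a$ preserve $T'$, because $yD_a(h/y)=D_ah-(h/y)D_ay$ for $h\in\m_T$.

At every stage the $f_i$ are obtained from the $\phi_i$ by a matrix over $T$ whose determinant is a unit times $u$. We also have $\omega_{T/S}=\eta^{-1}T$ and $\sum\mu_i=r\mu-v(u)$, and Lemma~\ref{lem:blowup} gives $\delta(S)\geq\delta(T)+v(\eta)$. In cases (ii) and (iii), complete the $\phi_i$ to regular parameters by elements $\pi_1,\dots,\pi_{d-r}$. Lemma~\ref{lem:coords} gives $\delta(T)\geq r\mu-v(u)+\sum v(\pi_a)$, hence
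\begin{equation}\label{eq:budget}
v(\eta)-v(u)+\sum_a v(\pi_a)\leq C.
\end{equation}

Let $\sigma_1$ and $\sigma_2$ be the sums of the values $j$ over the steps of types (i) and (ii) taken so far. We claim that
\begin{equation}\label{eq:sigma}
\sigma_1\leq b,\qquad \sigma_2\leq |C|+(r+2)b,\qquad v(\Theta)=v(\Theta_0)-\sigma_1,
\end{equation}
where $\Theta=\det(D_a\phi_i)$. Suppose this holds before some step. Then both before and after the step we have $\mu_i\geq\mu-2(B+b)>b$. In particular the new $\phi_i$ lie in the maximal ideal, as required.

The replacement in (i) multiplies $\Theta$ by a unit modulo the $\phi_i$, so it does not change $v(\Theta)$. Next we have
$$D'_a\phi'_i=y^{1-s_i}D_a\phi_i-s_i(D_ay)\phi'_i.$$
Modulo the $\phi'_i$, the new determinant is thus $\Theta/y$ in case (i) and $\Theta$ in case (ii). Since $v(\phi_i')>b$, the last equality in \eqref{eq:sigma} persists. It implies $\sigma_1\leq b$.

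A step of type (i) changes $v(\eta)-v(u)$ by $(d-r-2)j\geq-(r+1)j$. A step of type (ii) changes it by $(d-r-1)j\geq j$. Just before a step of type (ii), inequality \eqref{eq:budget} therefore gives $\sigma_2\leq C+(r+1)b$, and the step adds at most $b$. This proves \eqref{eq:sigma}. Each step increases $\sigma_1+\sigma_2$, so the process stops.

Consider the final chart. We have $d\neq r$, since $v(\phi_i)>b\geq j$ shows that the $\phi_i$ do not generate $\m_T$. So $d=r+1$, and $\cO_E=T/(\phi_1,\dots,\phi_r)$ is a discrete valuation ring with uniformizer $\pi_1$. Put $q=v(\pi_1)$. If $h\in T$ and $v(h)\leq b$, then $h$ is nonzero in $\cO_E$. Writing it as a unit times a power of $\pi_1$ modulo the $\phi_i$, we find
$$v(h)=q\ord_E(h).$$
This applies to $g$ and to each element $y$ used in the construction, hence by multiplicativity to $u$ and $\eta$.

After inverting these elements $y$, the ring $T$ becomes a localization of $S$, and the $\phi_i$ generate the same ideal as the $f_i$. Thus $\Frac\cO_E=\Frac R$, and $E$ is a divisor over $R$. Now apply adjunction to the regular immersions defined by the $\phi_i$ and by the $f_i$. Since $f_1\wedge\dots\wedge f_r$ is a unit times $u\,\phi_1\wedge\dots\wedge\phi_r$, we get $\omega_{\cO_E/R}=(u/\eta)\cO_E$. Therefore
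$$q\,a(E)=q+v(\eta)-v(u),$$
which is at most $C$ by \eqref{eq:budget}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:estimate}]
Let $Z$ be an irreducible component of the given set, and write $\dim Z=n(m+1)-C$. It is invariant under $k^\times$, so it contains the zero jet. By Lemma~\ref{lem:arcs} there is an arc $\gamma_0$ over $k$ which factors through $R$, has zero $m$-jet, and along which $g\Theta_0$ has finite order $b$.

Take $M\geq\max(m,b,\mu_0)$, where $\mu_0$ is given by Lemma~\ref{lem:neron}. Let $Z'$ be an irreducible component of the preimage of $Z$ in $J_M$ which contains the $M$-jet of $\gamma_0$. By Lemma~\ref{lem:krull} we have $\dim Z'\geq n(M+1)-C$.

Let $\gamma$ be an arc over a perfect field whose $M$-jet is the generic point of $Z'$, and whose higher coefficients are independent indeterminates. Then
$$\delta(S)=N(M+1)-\dim Z'\leq r(M+1)+C.$$
Along $\gamma$ we have $v(f_i)\geq M+1$ and $v(g)\geq e$. We also have $v(g\Theta_0)\leq b$, since $(g\Theta_0)^{(b)}$ does not vanish identically on $Z'$. Lemma~\ref{lem:neron} with $\mu=M+1$ now gives
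\[
C\geq q\,a(E)\geq\epsilon\, q\ord_E(g)\geq\epsilon e. \qedhere
\]
\end{proof}

\section{Newton polygons}\label{sec:newton}

This section produces rational curves from families of jets. It does not use any hypothesis on discrepancies.

Let $g_0,\dots,g_l\in\m_S$ have nonzero images in $R$. Let $Y\subset\bP^l_R$ be the blowup of the ideal they generate, and let $F\subset\bP^l_k$ be its closed fiber. Choose finitely many homogeneous polynomials $\Phi\in S[U_0,\dots,U_l]$ lifting generators of the ideal of relations of the Rees algebra, and let $D\geq 1$ bound their degrees. Then $\Phi(g_0,\dots,g_l)\in(f_1,\dots,f_r)$, and the reductions $\overline\Phi$ modulo $\m_S$ define $F$.

Put $w_i=(g_0^{(i)},\dots,g_l^{(i)})$. The \emph{order} of a jet in $J_m$ is the least $i\leq m$ for which $w_i\neq 0$, and is infinite if there is no such $i$. If the order $e$ is finite, the \emph{center} of the jet is $[w_e]\in\bP^l$. Both depend only on the $e$-jet and are invariant under $k^\times$. If an arc factors through $\cO_{Y,\zeta}$ as in Lemma~\ref{lem:arcs} and $v(g_0)<\infty$, then its sufficiently long jets have center $\zeta$.

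\begin{Proposition}\label{prop:newton}
Let $Z\subset J_m$ be closed and irreducible, and let $H\subset F$ be closed. Suppose that the $k$-points of some nonempty open $U\subset Z$ have finite order and center in $H$. If $\gamma\in Z(k)$ has order $e$ and $De\leq m$, then its center lies in $F$ and is joined in degree $\leq e$ to a point of $H$.
\end{Proposition}

We will need initial forms in $\cO=\cO_c(A)$, where $A$ is the perfection of the local ring of a smooth $k$-curve at a closed point. Let $s$ be a local parameter of the curve, and normalize the valuation of $A$ by $\val(s)=1$. Fix a real $\rho>0$. For $\lambda\geq 0$ let $\cF^\lambda\subset\cO$ be the ideal generated by all $[a]t^i$ with $\val(a)+\rho i\geq\lambda$, and let $\cF^{>\lambda}=\bigcup_{\lambda'>\lambda}\cF^{\lambda'}$. This filtration is multiplicative, so $\gr\cO=\bigoplus_\lambda\cF^\lambda/\cF^{>\lambda}$ is a graded ring.

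\begin{Lemma}\label{lem:graded}
An element $h$ lies in $\cF^\lambda$ if and only if $\val(h^{(i)})+\rho i\geq\lambda$ for all $i$. Moreover $\gr\cO\cong k[s^{1/p^\infty},t]$, with $s^\alpha t^i$ corresponding to the class of $[s^\alpha]t^i$ in degree $\alpha+\rho i$.
\end{Lemma}
\begin{proof}
The condition is sufficient because $\cF^\lambda$ contains a power of $t$. For the converse, let $\cF_i$ be the ideal generated by those generators of $\cF^\lambda$ in which $t$ has exponent at least $i$. Since $A$ is a valuation ring, any $h\in\cF_i$ is congruent modulo $\cF_{i+1}$ to $[a]t^ih'$, for a single generator $[a]t^i$ and some $h'\in\cO$. It is then congruent to $[ah'^{(0)}]t^i$. Starting from $\cF_0=\cF^\lambda$, this computes the expansion of $h$ term by term and shows that each term satisfies the inequality.

It follows that $\cF^{>0}$ is the kernel of $\cO\to A\to k$, so $\gr\cO$ is a $k$-algebra. The classes of the $[s^\alpha]t^i$ with $\alpha+\rho i=\lambda$ span its degree $\lambda$ part. They are linearly independent by the first claim, and they multiply as monomials.
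\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:newton}]
After shrinking $U$, the order has a constant value $e'\leq e$ on it. Choose a map from a smooth connected pointed curve to $Z$ which sends the marked point to $\gamma$ and the generic point into $U$. Let $A$ be the perfection of the local ring at the marked point. Setting the coordinates $x_a^{(i)}$ with $i>m$ to zero, we obtain an arc $\psi:S\to\cO=\cO_c(A)$. It satisfies $\psi(\m_S)\subset t\cO$ and $\psi(f_b)\in t^{m+1}\cO$ for all $b$.

Consider the vectors $w_i\in A^{l+1}$ of this arc. For $w_i\neq 0$, let $\alpha_i$ be the least valuation of an entry, and let $\overline w_i\in k^{l+1}$ be the reduction of $s^{-\alpha_i}w_i$. Set $\alpha_i=\infty$ if $w_i=0$. The first index with $\alpha_i$ finite is $e'$, and the first with $\alpha_i=0$ is $e$. The point $[\overline w_e]$ is the center of $\gamma$. The point $[\overline w_{e'}]$ is the limit of the centers along the curve, so it lies in $H$.

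Given $\rho>0$, let $\lambda=\min_i(\alpha_i+\rho i)$, and let $I_\rho$ be the set of indices attaining the minimum. Then $\lambda\leq\rho e$ and $I_\rho\subset[e',e]$. The entries of $(\psi(g_0),\dots,\psi(g_l))$ lie in $\cF^\lambda$, and their classes in degree $\lambda$ form the vector
$$G_\rho=\sum_{i\in I_\rho}\overline w_i\,s^{\alpha_i}t^i.$$
Let $\Phi$ be one of the chosen equations, of degree $d\leq D$. The class of $\psi(\Phi(g_0,\dots,g_l))$ in degree $d\lambda$ is $\overline\Phi(G_\rho)$. On the other hand, this element lies in $t^{m+1}\cO\subset\cF^{\rho(m+1)}$, and $\rho(m+1)>\rho De\geq d\lambda$. Hence $\overline\Phi(G_\rho)=0$.

Setting every $s^\alpha$ equal to $1$, we see that
$$t\mapsto\Big[\sum_{i\in I_\rho}\overline w_i\,t^i\Big]$$
defines a morphism $\bP^1\to F$. If $i_-$ and $i_+$ are the least and greatest elements of $I_\rho$, it has degree at most $i_+-i_-$ and sends $0$ to $[\overline w_{i_-}]$ and $\infty$ to $[\overline w_{i_+}]$.

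For large $\rho$ we have $I_\rho=\{e'\}$, and for small $\rho$ we have $I_\rho=\{e\}$. In between, the pairs $i_-<i_+$ run through the consecutive edges of the lower convex hull of the points $(i,\alpha_i)$. The corresponding curves form a chain from $[\overline w_{e'}]$ to $[\overline w_e]$ of total degree at most $e-e'$.
\end{proof}

\section{Rational chain connectedness}\label{sec:rcc}

We first prove the main result for germs (Theorem~\ref{thm:local}). We then pass to arbitrary geometric fibers (Theorem~\ref{thm:global}) and record the consequences mentioned in the introduction.

\subsection{Germs}

\begin{Theorem}\label{thm:local}
Let $R$ be a normal complete intersection germ which is stably klt. Then the closed fiber of every proper birational morphism $Y\to\Spec R$ is rationally chain connected.
\end{Theorem}
\begin{proof}
By Chow's lemma $Y$ is dominated by the blowup of a nonzero ideal, which we may take to lie in $\m_R$. Rational chain connectedness passes to images, so we may assume $Y$ is this blowup. We use the notation of Section~\ref{sec:newton}.

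Let $\zeta,\zeta'\in F(k)$. By Lemma~\ref{lem:arcs} there is an arc $\gamma$ over $k$ which factors through $R$ and has center $\zeta$ and finite order $e_1$. Apply Proposition~\ref{prop:estimate} to $g_0$, and choose $e$ with $\epsilon e>n(e_1+1)$. Then for all $M\geq e$ we have
\begin{equation}\label{eq:deep}
\dim\{\text{jets in } J_M \text{ of order at least } e\}<n(M-e_1).
\end{equation}
Let $H\subset F$ be the closed set of points joined to $\zeta$ in degree $\leq e$, and set $m=\max(De,e_1)$.

The fiber of $J_m\to J_{e_1}$ over the $e_1$-jet of $\gamma$ is nonempty. Choose an irreducible component $Z_0$ of it, and let $Z$ be the closure of $k^\times\cdot Z_0$. Then $Z$ is irreducible and contains the zero jet, and $\dim Z\geq n(m-e_1)$ by Lemma~\ref{lem:krull}. On a dense open subset of $Z$ the center is $\zeta$. By Proposition~\ref{prop:newton}, every $k$-point of $Z$ of order less than $e$ has its center in $H$.

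By Lemma~\ref{lem:arcs} again, there is an arc $\gamma'$ over $k$ which factors through $R$ and has center $\zeta'$, finite order $e_2$, and zero $m$-jet. Set $M=\max(m,De_2)$. The $M$-jet of $\gamma'$ lies in the preimage of $Z$ in $J_M$, and we let $Z'$ be an irreducible component of this preimage containing it. By Lemma~\ref{lem:krull},
$$\dim Z'\geq n(m-e_1)+n(M-m)=n(M-e_1).$$
Comparing with \eqref{eq:deep}, the open subset $U\subset Z'$ of jets of order less than $e$ is nonempty. A $k$-point of $U$ has the same order and center as its image in $Z$, so its center lies in $H$. Proposition~\ref{prop:newton}, applied to $Z'$ and the $M$-jet of $\gamma'$, now joins $\zeta'$ to a point of $H$. That point is in turn joined to $\zeta$.
\end{proof}

\subsection{Schemes}
Let $\Lambda$ be either a perfect field of positive characteristic, or a Dedekind domain of characteristic zero with perfect residue fields.

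\begin{Theorem}\label{thm:global}
Let $X$ be a normal integral scheme of finite type over $\Lambda$ whose local rings are complete intersections. Suppose that $X$ has canonical singularities and admits a resolution. Then every geometric fiber of every proper birational morphism $Y\to X$ is rationally chain connected.
\end{Theorem}
\begin{proof}
Over points of residue characteristic zero this is the theorem of Hacon and McKernan \cite{HM07} recalled in the introduction. So consider a geometric point $\Spec k\to X$ with $k$ of characteristic $p$. If $\Lambda$ is a field, put $\Lambda'=k$. Otherwise the point lies over a maximal ideal $\mathfrak p$ with perfect residue field $k_0$, and we put $\Lambda'=\widehat\Lambda_{\mathfrak p}\otimes_{W(k_0)}W$. In both cases $\Lambda'$ is finite over $W$, and $\Lambda\to\Lambda'$ is a regular homomorphism.

The geometric point defines a closed point of $X_{\Lambda'}$, with local ring $R$. Since $\Spec R\to X$ is regular, $R$ is a normal complete intersection germ. For the same reason, birational morphisms to $X$ pull back to birational morphisms to $\Spec R$, and resolutions to resolutions. The relative canonical divisor of a resolution of $X$ is effective and commutes with flat base change. Hence $R$ is stably klt by Proposition~\ref{prop:examples}, and Theorem~\ref{thm:local} applies to $Y\times_X\Spec R$.
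\end{proof}

\begin{Corollary}
Let $X$ be as in Theorem~\ref{thm:global}. Let $X\to X'$ be a finite surjective $\Lambda$-morphism onto a normal integral scheme of finite type, for example the identity.
\begin{enumerate}
\item Every geometric fiber of a proper birational morphism $Y'\to X'$ is rationally chain connected.
\item If $Y'$ is moreover normal and $E\subset Y'$ is an exceptional prime divisor, then every irreducible component of the geometric generic fiber of $E$ over its image is uniruled.
\item If $P$ is a proper $\Lambda$-scheme whose geometric fibers contain no rational curves, then every rational map $X'\dashrightarrow P$ over $\Lambda$ is a morphism.
\end{enumerate}
\end{Corollary}
\begin{proof}
For (1), let $Y$ be the reduced component of $Y'\times_{X'}X$ which is birational to $X$. It surjects onto $Y'$. By Theorem~\ref{thm:global}, a geometric fiber of $Y'\to X'$ is thus a finite union of rationally chain connected closed subsets. It is connected because $X'$ is normal, and the claim follows.

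For (2), take the geometric point to have values in an uncountable field. Each component in question has positive dimension and is a component of the corresponding fiber of $Y'$. By (1), any of its points which lies on no other component of that fiber lies on a rational curve inside it. Over an uncountable field this implies uniruledness \cite[Sec.~IV.1]{Kol96}.

For (3), apply (1) to the closure of the graph. Its geometric fibers over $X'$ embed in geometric fibers of $P$, so they are single points. The graph is then finite and birational over the normal scheme $X'$, hence isomorphic to it.
\end{proof}

\end{document}
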